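\documentclass{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\wind}{\mathrm w}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Soliton resolution for DNLS in $L^2$]{Soliton Resolution for the Derivative Nonlinear Schr\"odinger Equation with Arbitrary $L^2$ Data}
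\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution for the derivative nonlinear Schr\"odinger equation on the line for every initial datum in the scaling-critical space $L^2$. No decay, smallness or spectral condition is imposed. At large times the solution is a superposition of bright multi-solitons with explicit parameters and of finitely many modulated multi-solitons that contain algebraic solitons. The remainder tends to zero in the uniformly local $L^2$ norm, and in $L^\infty$ for data in $H^s$, $s>1/2$. We also compute the limiting distribution of mass among velocities, and show that the remainder need not be a modified free wave. The proof rests on showing that every limit of translates of the solution is reflectionless.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper describes the long-time behavior of every finite-mass solution of the derivative nonlinear Schr\"odinger equation (DNLS)
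\begin{equation}\label{DNLS}
iu_t+u_{xx}+i(|u|^2u)_x=0,\qquad u(x,0)=u_0(x).
\end{equation}
Reflection in $x$ changes the sign of the nonlinearity, and $u\mapsto \bar u(-x,-t)$ is a symmetry. So we lose nothing by fixing this sign and letting $t\to+\infty$. The mass $M=\|u_0\|_{L^2}^2$ is conserved and scale invariant.

Global well-posedness for large data was proved in $H^{2,2}=H^2\cap L^2(x^4dx)$ by Jenkins, Liu, Perry and Sulem \cite{JLPS1,JLPS3}, in $H^{1/2}$ by Bahouri and Perelman \cite{BP}, and in $L^2$ by Harrop-Griffiths, Killip, Ntekoume and Vi\c san \cite{HKNV}. The last result says that the flow on Schwartz functions extends to a jointly continuous map $\R\times L^2\to L^2$. This is what we mean by a solution. If $u_0\in H^s$ with $s\ge1/2$, the solution stays bounded in $H^s$ \cite{BLP}.

Less is known about large times. After work of Kitaev and Vartanian \cite{KV} and of Liu, Perry and Sulem \cite{LPS}, soliton resolution was proved in \cite{JLPS1,JLPS2} for data in $H^{2,2}$ with finitely many eigenvalues, all simple, and no spectral singularities. To our knowledge this is still the most general result. Its spectral hypothesis is generic, but fails for some Schwartz data (see \cite{JLPS1,Zhou}), and its decay hypothesis excludes the algebraic solitons of \eqref{DNLS}. For other equations, isolated spectral singularities are studied in \cite{Kam} and infinitely many solitons in \cite{Eck}. For recent results on the Benjamin--Ono equation, see \cite{GGM,BKV}.

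Here we remove both hypotheses.

\subsection{Spectral data}

Let $\lam=\zeta^2\in\C^+$, with $\zeta$ in the first quadrant. For $u\in L^2$ the Kaup--Newell system \cite{KN}
\begin{equation}\label{KN}
\psi_x=\begin{pmatrix}-i\zeta^2&\zeta u\\-\zeta\bar u&i\zeta^2\end{pmatrix}\psi
\end{equation}
has Jost solutions $e^{\mp i\lam x}m_\mp$, where $m_-\to e_1$ as $x\to-\infty$ and $m_+\to e_2$ as $x\to+\infty$. The function $a=\det(m_-,m_+)$ is analytic in $\C^+$ and conserved by the flow. By Lemma \ref{lem:rep} it has the form
\begin{equation}\label{rep}
a=\fa[\Lambda,\mu],\qquad
\fa[\Lambda,\mu](\lam):=\prod_{\lam_j\in\Lambda}\frac{1-\lam/\lam_j}{1-\lam/\bar\lam_j}\;
\exp\Big(\frac i2\int_\R\frac{\lam\,d\mu(s)}{s-\lam}\Big).
\end{equation}
Here $\Lambda\subset\C^+$ lists the \emph{eigenvalues} with multiplicity, $\mu$ is a positive measure with no atom in $(-\infty,0]$, and
\[
\fm(\Lambda,\mu):=4\sum_{\lam_j\in\Lambda}\arg\lam_j+\mu(\R)\le M .
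\]
The list $\Lambda$ may be infinite, and $\mu$ may have a singular part.

We write $F\equiv G\pmod B$ if $F-G$ vanishes at every zero of $B$ in $\C^+$, to at least the same order. The vectors $m_\pm$ never vanish, so
\begin{equation}\label{gamma}
m_-\equiv\gamma\,m_+\pmod a\qquad\text{at }x=t=0,
\end{equation}
where $\gamma$ is a nonvanishing jet at each eigenvalue. We call $\gamma$ the \emph{norming data}.

For $\xi\in\R$ let $\Lambda_\xi$ be the list of eigenvalues with real part $\xi$, and put
\[
B_\xi=\fa[\Lambda_\xi,0],\qquad M_\xi=\fm(\Lambda_\xi,0).
\]
Let $\Phi(p)=\frac34\int_{-\infty}^p(1-s^2)_+\,ds$, and define
\begin{equation}\label{beta}
\begin{aligned}
\beta^p_-&=\fa\big[\{\Re\lam_j>\xi\},\ \mu|_{(\xi,\infty)}+\Phi(p)\,\mu|_{\{\xi\}}\big],\\
\beta^p_+&=\fa\big[\{\Re\lam_j<\xi\},\ \mu|_{(-\infty,\xi)}+(1-\Phi(p))\,\mu|_{\{\xi\}}\big].
\end{aligned}
\end{equation}
Thus $a=\beta_-^pB_\xi\beta_+^p$.

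\begin{definition}\label{def:Q}
$Q_\xi(x,t)$ is the reflectionless solution of \eqref{DNLS} with eigenvalues $\Lambda_\xi$ and norming data $\gamma\beta_+^0/\beta_-^0$. If $\Lambda_\xi$ is empty, $Q_\xi=0$.
\end{definition}

This solution is constructed in Appendix \ref{app:sol}. It travels with velocity $-4\xi$. If $\Lambda_\xi$ is one simple eigenvalue, $Q_\xi$ is a bright soliton. If $\Lambda_\xi$ is finite, $Q_\xi$ is a breather or a higher-order soliton, and otherwise it is a limit of these.

To include algebraic solitons we allow real poles. For scalars and vectors put
\[
F^*(\zeta)=\overline{F(\bar\zeta)},\qquad (m_1,m_2)^*=(m_2^*,-m_1^*).
\]

\begin{definition}\label{def:multi}
A function $\phi\in L^2$ is a \emph{multi-soliton} if its Jost solution $m_+$ is rational in $\zeta$ and $m_-=a\,m_+^*$. Its eigenvalues are the conjugates of the poles of $m_+$ in the $\lam$-plane, counted with multiplicity.
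\end{definition}

Clearing denominators in the matrix $(m_+^*,m_+)$ gives a polynomial Darboux transformation from $0$ to $\phi$. If the only eigenvalue is $-\kappa<0$ and it is simple, then up to a translation and a constant phase $\phi$ is the \emph{algebraic soliton}
\begin{equation}\label{alg}
4\sqrt\kappa\,e^{2i\kappa x}\frac{1-4i\kappa x}{(1+4i\kappa x)^2}
\end{equation}
(Lemma \ref{lem:alg}). It has mass $4\pi$ and velocity $4\kappa$.

\subsection{Soliton resolution}

Let $\|f\|_*=\sup_{y\in\R}\|f\|_{L^2(y,y+1)}$. Our main result is:

\begin{theorem}\label{thm:main}
Let $u_0\in L^2(\R)$. There are a finite set $E\subset(-\infty,0)$ and, for $\nu\in E$, positive integers $n_\nu$ and functions $A_\nu(x,t)$ with the following properties.
\begin{itemize}
\item[(i)] For every finite set $\Xi\subset\R\setminus E$,
\begin{equation}\label{main}
\limsup_{t\to\infty}\Big\|u(t)-\sum_{\xi\in\Xi}Q_\xi(t)-\sum_{\nu\in E}A_\nu(t)\Big\|_*^2\le\sup_{\xi\notin\Xi\cup E}M_\xi .
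\end{equation}
\item[(ii)] For each $t$, $A_\nu(t)=\sum_i\phi_i$ is a sum of multi-solitons whose eigenvalues, taken together, are $\Lambda_\nu$ and $n_\nu$ copies of $\nu$. As $t\to\infty$, $\int|\phi_i\phi_j|\to0$ for $i\ne j$, and $\|A_\nu(t)\one_{|x+4\nu t|>\eps t}\|_*\to0$ for every $\eps>0$.
\item[(iii)] If $u_0\in H^s$ with $s>1/2$, the same holds with $L^\infty$ in place of $\|\cdot\|_*$, and with $C\sup M_\xi^{1-1/(2s)}$ on the right of \eqref{main}.
\item[(iv)] $E$ is empty if $u_0\in L^1$ or if $M<4\pi$.
\end{itemize}
\end{theorem}

Since $\sum_\xi M_\xi\le M$, the right side of \eqref{main} tends to zero as $\Xi$ grows. If $\Lambda$ is finite it can be made equal to zero. In particular, every solution with data in $H^{2,2}$ resolves uniformly into the explicit solutions $Q_\xi$.

The next theorem locates the mass, including that of the remainder. It also characterizes $E$ and the $n_\nu$. Put
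\[
M_-(x,t)=\int_{-\infty}^x|u(y,t)|^2dy,\qquad
\sigma=\mu+\sum_\xi M_\xi\,\delta_\xi+4\pi\sum_{\nu\in E}n_\nu\delta_\nu .
\]

\begin{theorem}\label{thm:mass}
Let $u_0\in L^2(\R)$. Then $\sigma(\R)=M$, and as $t\to\infty$:
\begin{itemize}
\item[(i)] $M_-(-4\xi t,t)\to\sigma((\xi,\infty))$ whenever $\sigma(\{\xi\})=0$;
\item[(ii)] if $\mu_0=\mu(\{\xi\})>0$ and $p\ne0$, then
\[
M_-\big(-4\xi t+3p(\xi\mu_0)^{1/3}t^{2/3},\,t\big)\to\sigma((\xi,\infty))+\mu_0\Phi(p)+M_\xi\one_{p>0}.
\]
\end{itemize}
\end{theorem}

One might hope that the remainder is a modified free wave $t^{-1/2}F(x/t)e^{i\Theta(x,t)}$, with $F\in L^2$ and $\Theta$ real, up to $o(1)$ in $L^2$. The mass of such a wave has an absolutely continuous distribution in $x/t$. The following example shows that this stronger form of resolution is false.

\begin{proposition}\label{prop:ex}
There is a nonzero $u_0\in L^2(\R)$ for which $\Lambda$ and $E$ are empty and $\mu=M\delta_1$. The solution satisfies $\|u(t)\|_*\to0$, but all its mass except $o(1)$ lies in a region $|x+4t|\le Ct^{2/3}$.
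\end{proposition}

\begin{remark}
Theorem \ref{thm:main} gives no rate of convergence. For the generic data of \cite{JLPS1,JLPS2}, those papers go further and compute the dispersive term of order $t^{-1/2}$. In that case our modification of the norming data agrees with theirs, up to a constant phase due to their gauge. We also do not determine the positions and phases inside $A_\nu$ beyond what (ii) says.
\end{remark}

The idea that limit points of an orbit are reflectionless comes from Remling's theorem on shifts \cite{Rem}; see \cite{Kot} for the KdV flow. Our proof is different, and uses the transfer matrix between two points of space-time. The splitting \eqref{beta} at the stationary point is that of Deift and Zhou \cite{DZ}. The scale $t^{2/3}$, the parabolic density in $\Phi$ and the phase used in Section \ref{sec:airy} occur in the work of Bilman, Ling and Miller on infinite-order rogue waves of the cubic NLS equation \cite{BLM,BM}. Proposition \ref{prop:ex} is a DNLS analogue of those waves.

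The paper is arranged as follows. Section \ref{sec:prelim} contains the function theory we need, and Section \ref{sec:direct} treats direct scattering for $L^2$ potentials. In Section \ref{sec:cont} we continue limits of Jost solutions across the real axis, on either side of the stationary point. Section \ref{sec:prof} deals with the stationary point itself and classifies the limits of translates of $u$. Theorems \ref{thm:main} and \ref{thm:mass} are proved in Section \ref{sec:large}. Appendix \ref{app:sol} constructs the reflectionless solutions, and Appendix \ref{app:ex} proves Proposition \ref{prop:ex}.

\subsection*{Notation Index}
\begin{itemize}
\item[$\eta$] The imaginary part of $\lam$.
\item[$\theta$] The phase $\lam x+2\lam^2t$, stationary at $\lam=-x/4t$.
\item[$m_{\pm,j}$] The $j$th entry of $m_\pm$. We write $m_\pm(x,t)$ for the solution $u$, and $m_\pm(x;v)$, $a_v$ for a potential $v$.
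\item[$\wind_\Gamma(F)$] The increment of $-2\arg F$ along a path $\Gamma$ from $0$ to $\infty$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

Call a family of analytic functions \emph{tempered} if $\log|F|\le C(1+|\eta|^{-3})$ with a common constant $C$. For an interval $I=(b,b')$, let $\Diamond$ be the open rhombus with diagonal $I$ whose sides make the angle $\pi/10$ with $I$. Put
\[
\chi(\lam)=\exp\big(-(\lam-b)^{-4}-(b'-\lam)^{-4}\big).
\]
Then $\chi>0$ on $I$, $|\chi|\le1$ on $\Diamond$, and $|\chi|\le\exp(-c|\eta|^{-4})$ on $\partial\Diamond$. So $\chi F$ is uniformly bounded on the sides of $\Diamond$ when $F$ is tempered. Part (i) below is a special case of Levinson's log-log theorem.

\begin{lemma}\label{lem:ft}
Let $\mathcal R=I_0\times(0,H)$ be a rectangle such that $\mathcal R\cup I_0$ contains the closed upper half of $\Diamond$.
\begin{itemize}
\item[(i)] If $U$ is subharmonic near $\overline\Diamond$ and $U\le K(1+|\eta|^{-3})$, then $U\le CK$ on compact subsets of $\Diamond$. Hence, if $s\in\R$ and $U\le Kr/|\eta|$ is subharmonic for $r/2<|\lam-s|<2r$, then $U\le CK$ on $|\lam-s|=r$.
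\item[(ii)] Let $h_n\to h\not\equiv0$ be analytic in $\C^+$, with $\log|h_n|\le C|\lam|/\eta$. If $F_n$ is analytic in $\mathcal R$ and $h_nF_n$ is tempered, then $F_n$ is tempered in every $I_1\times(0,H/2)$ with $I_1\Subset I_0$.
\item[(iii)] Let $F_n\to F$ in $\mathcal R$ and $G_n\to G$ in the reflection of $\mathcal R$ be tempered and continuous up to $I_0$. If $\int_I\chi|F_n-G_n|\to0$, then $G$ is the analytic continuation of $F$ across $I$.
\item[(iv)] Let $F_n$ be tempered in $\mathcal R$ and continuous up to $I_0$, with $\Re F_n\ge0$ on $I$. Then $\int_I\chi\Re F_n\le C$, and $|F_n|\le C/\eta$ near each point of $I$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Apply the maximum principle to $U+K\log|\chi|$. The second statement follows by scaling.

(ii) Choose $H'>H$ such that $h$ has no zero on $\overline{I_0}+iH'$. Given $\lam$, let $D$ be the disc with center $\Re\lam+iH'$ and radius $H'-\eta/4$. On $D$ we have $\log^+|h_n|\le C/\eta$, so the mean value inequality gives $\int_D\log^-|h_n|\le C/\eta$ for large $n$. Now average $\log|F_n|\le\log|h_nF_n|+\log^-|h_n|$ over the disc of radius $c\eta$ about $\lam$, which lies in $D\cap\mathcal R$ if $c$ is small.

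(iii) Add Cauchy's formulas for the two halves of $\Diamond$. This expresses $\chi F_n$ in the upper half and $\chi G_n$ in the lower half as one Cauchy integral over $\partial\Diamond$, plus the Cauchy integral of $\chi(F_n-G_n)$ over $I$. The first converges, by dominated convergence, to a function analytic in $\Diamond$. The second tends to zero.

(iv) The integral of $\chi F_n$ over $I$ equals its integral over the two upper sides, which is bounded. Cauchy's formula at $\lam$ and the conjugate of Cauchy's formula at $\bar\lam$ give
\[
\chi F_n(\lam)=\frac1{\pi i}\int_I\frac{\chi\Re F_n}{s-\lam}\,ds+O(1)
\]
away from the sides.
\end{proof}

Let $F\not\equiv0$ be bounded and analytic in an upper half-disc centered at $\xi>0$. We denote by $\tau(F)$ the largest $c\ge0$ for which $e^{ic/(\lam-\xi)}F$ is bounded there. Up to normalization, this is the point mass at $\xi$ of the singular inner factor of $F$ \cite[Chapter II]{Gar}. Therefore
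\begin{equation}\label{tau}
\tau(FG)=\tau(F)+\tau(G),\qquad \tau(\fa[\Lambda,\mu])=\tfrac12\,\xi\,\mu(\{\xi\}).
\end{equation}
For a vector, $\tau$ is the minimum over its nonzero entries.

\section{The Direct Scattering Map}\label{sec:direct}

We collect here the properties of the Jost solutions that survive for $L^2$ potentials. Several of them appear in \cite[Section 2]{BP} in terms of determinants.

\subsection{Jost solutions}

For a potential $v$, the vector $m=m_-$ solves
\[
m_1'=\zeta vm_2,\qquad m_2'=2i\lam m_2-\zeta\bar vm_1 .
\]
Eliminating $m_2$ gives the Volterra equation
\begin{equation}\label{volterra}
m_1(x)=1-\lam\int_{-\infty}^x\bar v(s)m_1(s)\int_s^xe^{2i\lam(y-s)}v(y)\,dy\,ds .
\end{equation}
Its kernel is dominated by a function of $s$ with $L^1$ norm at most $|\lam|\|v\|_2^2/2\eta$. So $m_-$, and likewise $m_+$, exists for $v\in L^2$, is analytic in $\lam$, and satisfies
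\begin{equation}\label{lip}
\sup_x|m_\pm(x;v)-m_\pm(x;\tilde v)|\le C\big(\|v\|_2,\|\tilde v\|_2,|\lam|/\eta\big)\,\|v-\tilde v\|_2 .
\end{equation}
Moreover,
\begin{equation}\label{trunc}
m_{-,1}(x;v)=a_{v\one_{(-\infty,x)}},\qquad m_{+,2}(x;v)=a_{v\one_{(x,\infty)}} .
\end{equation}
These two entries are even in $\zeta$, and the other two are odd. This defines $m_\pm$ in the third quadrant, and hence $m_\pm^*$ in the second and fourth. Near $\R\setminus\{0\}$ we use $\lam$ and $\zeta$ interchangeably as local coordinates.

From
\[
(|m|^2)'\le-4\eta|m_2|^2+4\Im\zeta\,|v||m_1||m_2|\le\tfrac12\tan(\arg\zeta)\,|v|^2|m|^2
\]
we obtain
\begin{equation}\label{energy}
|m_-(x')|\le|m_-(x)|\exp\Big(\frac{\tan\arg\zeta}4\int_x^{x'}|v|^2\Big),\qquad -\infty\le x\le x',
\end{equation}
and the mirror image for $m_+$. Thus $\log|m_\pm|\le C|\lam|/\eta$, and $m_\pm$ is bounded near the positive axis. The constants depend only on $\|v\|_2$.

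If $v\in L^1$, then \eqref{volterra} also shows that $m_\pm$ extends continuously to $\overline{\C^+}$. It depends continuously on $v\in L^1$, uniformly on compact sets of $\lam$. For real $\lam$ we then have
\begin{equation}\label{unit}
|m_{+,2}|^2+\sgn(\lam)|m_{+,1}|^2=|m_{-,1}|^2+\sgn(\lam)|m_{-,2}|^2=1 .
\end{equation}
In particular $|a_v|\ge1$ on the negative axis.

\subsection{The trace formula}

A Schwartz potential is \emph{regular} if $a_v$ has only simple zeros in $\C^+$ and none on $\R$. We use the following facts from \cite[Section 2.1]{BP}. Regular potentials are dense in the Schwartz class, and they satisfy
\begin{equation}\label{trace}
a_v=\fa[\Lambda,\mu],\qquad d\mu=-\frac{\log|a_v(s)|^2}{\pi s}\,ds\ge0,\qquad\|v\|_2^2=\fm(\Lambda,\mu).
\end{equation}

\begin{lemma}\label{lem:rep}
Let $v_n$ be bounded in $L^2$. Every locally uniform limit of $a_{v_n}$ has the form $\omega\,\fa[\Lambda,\mu]$, where $|\omega|=1$, $\mu\ge0$, $\mu(\{0\})=0$ and $\fm(\Lambda,\mu)\le\liminf\|v_n\|_2^2$. For a single $v\in L^2$ we have in addition:
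\begin{itemize}
\item[(i)] $\omega=1$, and $a_v$ has no zeros in $\Re\lam\le0$ if $\|v\|_2^2<2\pi$;
\item[(ii)] $\log|m_\pm(x;v)|\le\eps/\eta+C_\eps$ near each point of $\R\setminus\{0\}$, for every $\eps>0$, and $\mu$ has no atom on the negative axis;
\item[(iii)] $\tau(m_\pm(x;v))=0$ at every $\xi>0$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{lip} we may take $v_n$ regular. The number of zeros with argument at least $\pi/4$ is bounded. Along a subsequence, each of the corresponding factors in \eqref{rep} tends to a factor of the same kind or to a unimodular constant. For the other zeros $z=re^{i\varphi}$ we use
\begin{equation}\label{arc}
\log\frac{1-\lam/z}{1-\lam/\bar z}=\int_{-\varphi}^{\varphi}\frac{i\lam\,d\varphi'}{re^{i\varphi'}-\lam},\qquad \arg\lam>\varphi .
\end{equation}
For $\lam\in i\R_+$, the logarithm of the remaining part of $a_{v_n}$ is therefore the integral of a fixed kernel against the measure $\mu_n+4\sum\arg z\,\delta_z$. The kernel is continuous on the compact set $\{0\le\arg z\le\pi/4\}\cup\R\cup\{\infty\}$, and equals $\frac i2\lam/(s-\lam)$ at $z=s\in\R$. Pass to a weak limit of these measures. An atom at $0$ contributes a unimodular constant, and an atom at $\infty$ contributes nothing. This proves the first claim.

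(i) By \eqref{lip} and density, $a_v(i\kappa)\to1$ as $\kappa\to0$. The same is true of $\fa[\Lambda,\mu]$, by \eqref{arc}, so $\omega=1$. A zero with $\Re\lam\le0$ contributes at least $2\pi$ to $\fm$.

(ii) and (iii). The vectors $m_+(x)$ and $m_+(L)$ are related by an invertible matrix that is entire in $\zeta$. Let $L\to\infty$. Then \eqref{energy} gives the growth bound, and \eqref{tau} and \eqref{trunc} give
\[
\tau(m_+(x))=\tau(m_+(L))\le\tfrac\xi2\int_L^\infty|v|^2\to0 .
\]
The same argument applies to $m_-$. An atom at $s<0$ would give $\log|a_v(s+i\eta)|\sim|s|\mu(\{s\})/2\eta$, against the growth bound.
\end{proof}

The data $(\Lambda,\mu)$ are determined by the function, because $\log|\fa(s+i\eta)|\,ds\to-\frac\pi2s\,d\mu(s)$ weakly on $\R\setminus\{0\}$. They add under multiplication. If $\Gamma$ is a ray in $\C^+$ whose argument exceeds that of every $\lam_j$, then \eqref{arc} gives
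\begin{equation}\label{wind}
\wind_\Gamma(\fa[\Lambda,\mu])=\fm(\Lambda,\mu).
\end{equation}

\begin{lemma}\label{lem:fact}
Let $v_n$ be bounded in $L^2$ and converge to $\phi$ in $L^2_{\rm loc}$. Along a subsequence,
\[
m_\pm(y;v_n)\to\alpha_\pm m_\pm(y;\phi),\qquad a_{v_n}\to\alpha_-a_\phi\alpha_+ ,
\]
locally uniformly in $(y,\lam)$. The functions $\alpha_\pm(\lam)$ have the form $\omega\,\fa[\Lambda,\mu]$.
\end{lemma}

\begin{proof}
By compactness, $m_+(y;v_n)$ converges along a subsequence to a bounded solution $m$ of the system with potential $\phi$. The Wronskian $e^{2i\lam y}\det(m,m_+(y;\phi))$ is constant and tends to $0$ as $y\to\infty$. So $m=\alpha_+m_+(y;\phi)$, where $\alpha_+=\lim_{y\to\infty}m_2(y)$. By \eqref{trunc}, Lemma \ref{lem:rep} applies to $\alpha_+$. Treat $m_-$ in the same way and take determinants.
\end{proof}

\subsection{Time evolution}\label{sec:time}

For a Schwartz solution, $e^{\mp i\theta}m_\mp$ solve both equations of the Lax pair \cite{KN,BP}. The coefficients of these equations are polynomial in $\zeta$, have trace zero, and commute with $*$. So for any two points $P',P$ of space-time there is a transfer matrix $T$, entire in $\zeta$, with $\det T=1$ and $(T\psi)^*=T\psi^*$, such that
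\begin{equation}\label{T}
m_\mp(P)=e^{\pm i\vartheta}Tk_\mp,\qquad k_\pm:=m_\pm(P'),\quad\vartheta:=\theta(P)-\theta(P').
\end{equation}
Expanding a constant vector $e$ in the basis $k_\pm$, we get
\begin{equation}\label{Te}
a\,Te=\det(e,k_+)\,e^{-i\vartheta}m_-(P)+\det(k_-,e)\,e^{i\vartheta}m_+(P).
\end{equation}

Now let $u_0\in L^2$. Fix once and for all regular Schwartz data $u_0^l\to u_0$, with solutions $u^l$. If $u_0\in L^1$, we require convergence in $L^1$ as well. By \eqref{trace}, $a_{u_0^l}$ has a bounded number of zeros in $\Re\lam\le0$. Passing to a subsequence, we assume that each of them converges in the Riemann sphere. Let
\[
E'\subset(-\infty,0)
\]
be the finite set of their negative limits. If $u_0\in L^1$, then $E'=\emptyset$, because $a_{u_0^l}\to a$ locally uniformly in $\overline{\C^+}$ and $|a|\ge1$ on the negative axis.

For fixed $P$ and $P'$, the transfer matrices of $u^l$ are tempered on both sides of $\R\setminus\{0\}$, by \eqref{Te}, Lemma \ref{lem:ft}(ii) and symmetry. By Lemma \ref{lem:ft}(i) and the maximum principle they form a normal family for $\zeta\ne0$. Hence \eqref{T} and \eqref{Te} hold for $u$, with $T$ analytic for $\zeta\neq0$. It follows that $a$ is conserved, and from \eqref{gamma} that
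\begin{equation}\label{cong}
m_-(x,t)\equiv\gamma e^{2i\theta}m_+(x,t)\pmod a .
\end{equation}

\section{Continuation Across the Real Axis}\label{sec:cont}

\subsection{The main step}

The relation $m_-/a=m_+^*$ on the real axis says that the reflection coefficient vanishes. We show that it holds for limits of Jost solutions wherever the phase increases rapidly.

\begin{proposition}\label{prop:cont}
Let $v_n$ be Schwartz solutions of bounded mass, let $P_n,P_n'$ be points of space-time, and let $I_0\Subset\R\setminus\{0\}$ be an open interval. Write $k=m_+(P_n';v_n)$ and $\vartheta_n=\theta(P_n)-\theta(P_n')$. Suppose that:
\begin{itemize}
\item[(a)] $m_\pm(P_n;v_n)\to m^\infty_\pm$ and $a_{v_n}\to a$ in $\C^+$;
\item[(b)] $d\vartheta_n/d\lam\to+\infty$ uniformly on $I_0$;
\item[(c)] $k_2\to\omega$ in $\C^+$, where $\omega$ is a unimodular constant;
\item[(d)] if $I_0\subset(-\infty,0)$, then $k_2$ has no zeros in $I_0\times(0,1)$.
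\end{itemize}
Then $m_-^\infty/a$ is analytic in $I_0\times(0,\infty)$, and $(m_+^\infty)^*$ is its analytic continuation across $I_0$.
\end{proposition}

\begin{proof}
We drop the index $n$. The vector $V=e^{i\vartheta}Te_1$ is entire in $\zeta$, and \eqref{Te} reads
\[
a_{v_n}V=k_2\,m_--e^{2i\vartheta}k_{-,2}\,m_+ .
\]
Since $\Im\vartheta(\lam)=\eta\,\vartheta'(\Re\lam)$, the factor $e^{2i\vartheta}$ is bounded by $1$ above $I_0$ and tends to $0$ there. So $V\to\omega m_-^\infty/a$, this limit is analytic, and $V$ is tempered by Lemma \ref{lem:ft}(ii).

On the real axis, \eqref{unit} gives $e_1=k_2k^*+\sgn(\lam)\bar k_1k$. Apply $e^{i\vartheta}T$ and use \eqref{T} to get
\begin{equation}\label{key}
V=k_2\,m_+^*+\sgn(\lam)\,\bar k_1e^{2i\vartheta}m_+ .
\end{equation}
Let $I\Subset I_0$ be a short interval, with weight $\chi$.

\emph{Positive axis.} Here $|m_+|=|k|=1$. Moving the contour to the upper sides of $\Diamond$ and using (c), we find
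\[
\int_I\chi|k_2-\omega|^2\le2\Re\int_I\chi\,(1-\bar\omega k_2)\to0 .
\]
Hence $\int_I\chi|k_1|^2\to0$ as well, and \eqref{key} gives $\int_I\chi|V-\omega m_+^*|\to0$. Lemma \ref{lem:ft}(iii) finishes this case.

\emph{Negative axis.} Here $|k_2|\ge1$, and $1/k_2$ is tempered by (d) and Lemma \ref{lem:ft}(ii). The previous argument, applied to $1/k_2$, shows that $k_2\to\omega$ and $k_1/k_2\to0$ in measure on $I$.

We also need an $L^2$ bound. Write $m_+=(y_1,y_2)$, so that $m_+^*=(\bar y_2,\bar y_1)$ on $I$. The function $F=(y_2V_1+y_1V_2)/k_2$ is analytic and tempered above $I$. On $I$, \eqref{key} and \eqref{unit} give
\[
\Re F=|m_+|^2-2\Re\Big(\frac{\bar k_1}{k_2}e^{2i\vartheta}y_1y_2\Big)
\ge\Big(1-\Big|\frac{k_1}{k_2}\Big|\Big)|m_+|^2\ge\frac{|m_+|^2}{2|k_2|^2}.
\]
By Lemma \ref{lem:ft}(iv), $Y=m_+/k_2$ is bounded in $L^2(I,\chi\,d\lam)$. Now \eqref{key} can be written as
\[
\frac V{k_2^2}-\bar\omega^2Y^*=\Big(\frac{\bar k_2}{k_2}-\bar\omega^2\Big)Y^*-\frac{\bar k_1}{k_2}e^{2i\vartheta}Y .
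\]
The coefficients on the right are bounded and tend to zero in measure, so the right side tends to zero in $L^1(I,\chi\,d\lam)$. The two terms on the left converge, in their half-planes, to $\bar\omega m_-^\infty/a$ and $\bar\omega(m_+^\infty)^*$. Apply Lemma \ref{lem:ft}(iii).
\end{proof}

The symmetry $u\mapsto\bar u(-x,-t)$ exchanges $m_+$ with $m_-$, swapping their entries, and changes the sign of $\theta$. It turns Proposition \ref{prop:cont} into a mirror statement. There $d\vartheta_n/d\lam\to-\infty$, the role of $k_2$ is played by $m_{-,1}(P_n')$, and $m_+^\infty/a$ continues to $-(m_-^\infty)^*$.

\subsection{Low and high frequencies}

As a first application, we show that no mass escapes to frequency $0$ or $\infty$. The equicontinuity in the next statement is due to Harrop-Griffiths, Killip and Vi\c san \cite{HKV}. Here it comes out of the same proof.

\begin{proposition}\label{prop:tight}
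The family $u(t)$, $t\in\R$, is equicontinuous in $L^2$. Along any ray in $\C^+$, and uniformly in $(x,t)$,
\[
m_{-,1},\ m_{+,2}\to1\quad(\lam\to0),\qquad m_{-,1}-e^{-iM_-(x,t)/2}\to0\quad(\lam\to\infty).
\]
\end{proposition}

\begin{proof}
Let $f=m_{-,2}/m_{-,1}$ at $\lam=i\kappa$. We first show that $\sup_{x,t}|f|\to0$ as $\kappa\to0$ or $\kappa\to\infty$.

Take such a sequence $\kappa_n$, and any points $P_n=(x_n,t_n)$. By \eqref{rep}, $a(\kappa_n\lam)$ tends to a unimodular constant $\omega$. If $R_n\to\infty$ slowly, the compact set
\[
K_n=\{\Re\lam\le0,\ \eta\ge0,\ \kappa_n/R_n\le|\lam|\le\kappa_nR_n\}
\]
contains none of the limits of zeros from Section \ref{sec:time}. Choose $l_n\to\infty$ so large that $a_{u_0^{l_n}}$ has no zeros in $K_n$ and $\|u^{l_n}(t_n)-u(t_n)\|_2\to0$. Then choose $x_n'\to-\infty$ so fast that $\kappa_n(x_n-x_n')\to\infty$, and that for $u^{l_n}$ the function $m_{+,2}(x_n',t_n)$ has no zeros in $K_n$ and is close to $a_{u_0^{l_n}}$.

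Rescale the solutions so that $\kappa_n$ becomes $1$; the estimate \eqref{lip} is scale invariant. Along a subsequence, Proposition \ref{prop:cont} applies on every $I_0$, with $P_n'=(x_n',t_n)$. So $m_-^\infty/\omega$ and $(m_+^\infty)^*$ form one function, analytic for $\zeta\ne0$, whose logarithmic modulus is at most $C|\lam|/|\eta|$. By Lemma \ref{lem:ft}(i) it is bounded, hence constant. Its odd entry vanishes. Its even entry does not, because $\det(m_-^\infty,m_+^\infty)=\omega$. Thus $f(P_n)\to0$, as claimed.

The function $f$ solves $f'+2\kappa f=-\zeta(\bar u+uf^2)$, and $(\log m_{-,1})'=\zeta uf$. Let $R_\kappa=2\kappa(2\kappa+\partial_x)^{-1}$, a contraction on $L^2$. Then, uniformly in $(x,t)$,
\begin{equation}\label{ric}
m_{-,1}(x,t,i\kappa)=\exp\Big(-\frac i2\int_{-\infty}^xu\,R_\kappa\bar u\,dy+o(1)\Big).
\end{equation}
By Plancherel's theorem, $\Re\int uR_\kappa\bar u=\|R_\kappa\bar u\|_2^2$. Let $x\to\infty$ in \eqref{ric} and use the conservation of $a$. We find that $\|R_\kappa\bar u(t)\|_2^2-\|R_\kappa\bar u_0\|_2^2$ lies within $o(1)$ of $4\pi\Z$. It is continuous in $t$ and vanishes at $t=0$, so it is $o(1)$.

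As $\kappa\to0$, this gives $R_\kappa\bar u(t)\to0$. As $\kappa\to\infty$, it gives
\[
\|\bar u(t)-R_\kappa\bar u(t)\|_2^2=M-\|R_\kappa\bar u(t)\|_2^2\to0,
\]
which is equicontinuity. Both limits are uniform in $t$. Inserting them in \eqref{ric} proves the claims for $m_{-,1}$ on the imaginary axis. Other rays follow from Montel's theorem, and $m_{+,2}$ follows by symmetry.
\end{proof}

\section{The Limiting Profiles}\label{sec:prof}

Let $t_n\to\infty$ and $x_n\in\R$. By Proposition \ref{prop:tight} we may pass to a subsequence along which
\[
-x_n/4t_n\to\xi\in[-\infty,\infty],\qquad u(x_n+\cdot,t_n)\to\phi\quad\text{in }L^2_{\rm loc}.
\]
We call $\phi$ a \emph{profile with parameter $\xi$}. By Lemma \ref{lem:fact} we may also assume that
\begin{equation}\label{lim}
m_\pm(x_n+y,t_n)\to\alpha_\pm m_\pm(y;\phi),\qquad a=\alpha_-a_\phi\alpha_+ .
\end{equation}
Proposition \ref{prop:tight} shows that $\omega=1$ in the representation of $\alpha_\pm$. If $\mu_0=\mu(\{\xi\})>0$, we assume further that
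\[
p_n:=\frac{x_n+4\xi t_n}{3(\xi\mu_0)^{1/3}t_n^{2/3}}\to p\in[-\infty,\infty].
\]
Otherwise $\beta_\pm^p$ does not depend on $p$. For $\xi=\pm\infty$ we read \eqref{beta} literally and put $B_\xi=1$. In this section we prove:

\begin{theorem}\label{thm:prof}
Let $\phi$ be a profile with parameter $\xi$.
\begin{itemize}
\item[(i)] $\alpha_\pm=\beta_\pm^pB_\pm$ and $B_\xi=B_-a_\phi B_+$, where $B_\pm$ and $a_\phi$ are Blaschke products.
\item[(ii)] $m_+(y;\phi)$ extends meromorphically to the $\zeta$-sphere, with the points $\zeta^2=\xi$ removed if $a_\phi$ has infinitely many zeros, and $m_-(y;\phi)=a_\phi m_+(y;\phi)^*$. Its poles are the conjugates of the zeros of $a_\phi$, together with a pole of order $d(\phi)\ge0$ at $\lam=\xi$. We have $d(\phi)=0$ unless $\xi\in E'$.
\item[(iii)] $\phi(y)=\lim_{\zeta\to\infty}2i\zeta\,m_{+,1}/m_{+,2}$, and
\[
\|\phi\|_2^2=4\sum_{a_\phi(\lam_j)=0}\arg\lam_j+4\pi d(\phi).
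\]
\end{itemize}
\end{theorem}

Throughout, we fix $l_n\to\infty$ with $\|u^{l_n}(t_n)-u(t_n)\|_2\to0$. Then \eqref{lim} holds for $u^{l_n}$ too.

\subsection{Away from the stationary point}

\begin{lemma}\label{lem:away}
The zeros and the measures of $\alpha_+$ and $a_\phi$ lie in $\Re\lam\le\xi$. Those of $\alpha_-$ and $a_\phi$ lie in $\Re\lam\ge\xi$. The functions $a_\phi$ and $m_\pm(y;\phi)$ continue analytically across $\R\setminus\{0,\xi\}$, with $a_\phi a_\phi^*=1$ and $m_-=a_\phi m_+^*$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:cont} to $u^{l_n}$, with $P_n=(x_n+y,t_n)$, $P_n'=(\sqrt{t_n},0)$ and $I_0\Subset(\xi,\infty)\setminus\{0\}$. Condition (b) holds because
\[
\vartheta_n'=4t_n(\lam-\xi)+o(t_n)
\]
when $\xi$ is finite, and it is clear when $\xi=-\infty$. The mass of $u_0^{l_n}$ to the right of $\sqrt{t_n}$ tends to zero. So (c) and (d) hold with $\omega=1$, by \eqref{lip}, \eqref{trunc} and Lemma \ref{lem:rep}(i).

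It follows that
\[
F_y=\frac{m_-(y;\phi)}{\alpha_+a_\phi}
\]
is analytic above $I_0$ and continues to $\alpha_+^*m_+(y;\phi)^*$. By Lemma \ref{lem:ft}(ii) and (i), $F_y$ is locally bounded, uniformly in $y$. Let $y\to\pm\infty$ in its first entry. We find that $1/\alpha_+$ is analytic above $I_0$ and continues to $\alpha_+^*$, and that $1/(\alpha_+a_\phi)$ continues to $(\alpha_+a_\phi)^*$. So $\alpha_+$ and $a_\phi$ have no zeros above $I_0$, and they are analytic and unimodular on $I_0$. Their measures therefore vanish on $I_0$, and $m_-=a_\phi m_+^*$ there. The line $\Re\lam=0$, if it lies to the right of $\xi$, carries no poles of $F_y$ either: the formula for $a_{v_n}V$ in the proof of Proposition \ref{prop:cont} applies there as well.

For $I_0\Subset(-\infty,\xi)\setminus\{0\}$, use the mirror statement with $P_n'=(-\sqrt{t_n},0)$. It gives $m_+=-a_\phi m_-^*$, which is the same relation because $m^{**}=-m$.
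\end{proof}

The data of $\alpha_-$, $a_\phi$ and $\alpha_+$ add up to those of $a$. So Theorem \ref{thm:prof}(i) follows once we know how an atom of $\mu$ at $\xi$ is shared among the three factors. Such an atom can occur only for $\xi>0$.

\subsection{Local model at a positive stationary point}\label{sec:airy}

An atom left in $a_\phi$ would mean that a wave of the kind in Proposition \ref{prop:ex} refocuses at the times $t_n$. We rule this out by comparing the Jost solutions with Airy functions.

\begin{lemma}\label{lem:airy}
If $\mu_0>0$, then $\tau(\alpha_-)=\Phi(p)\tau(a)$, $\tau(\alpha_+)=(1-\Phi(p))\tau(a)$ and $\tau(a_\phi)=0$.
\end{lemma}

\begin{proof}
By \eqref{tau}, it is enough to prove the first two statements with $\ge$ in place of $=$.

Suppose first that $|p|<1$. Put $z=\lam-\xi$, $c=\xi\mu_0/4$ and $S=e^{-ic/z}$. Then $\tau(a)=2c$, and $a/S^2$ is bounded near $\xi$. We work in a fixed small half-disc $D=\{|z|<\delta,\ \Im z>0\}$, and write $t=t_n$. Constants do not depend on $n$ unless we say so.

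\emph{Step 1: two triples that sum to zero.} Use \eqref{Te} with $P'=(0,0)$ and $P=(x_n,t_n)$. By Lemma \ref{lem:rep}(iii), we can choose $e$ so that $\det(k_-,e)$ and $\det(e,k_+)$ both have $\tau=0$. Indeed, each condition excludes at most one direction. Put
\[
Y_0=\det(k_-,e)e^{i\theta}m_+(P),\qquad Y_1=\det(e,k_+)e^{-i\theta}m_-(P),\qquad Y_2=-a\,Te .
\]
Then $Y_0+Y_1+Y_2=0$. In $D$ we have $|Y_0|\le C|e^{i\theta}|$ and $|Y_1|\le C|e^{-i\theta}|$, by \eqref{energy}. For each fixed $n$, $Y_2/S^2$ is bounded in $D$.

Let $\Ai_j(Z)=\varpi_j\Ai(\varpi_jZ)$, where $\varpi_j=e^{-i\pi(2j+1)/3}$ and $j=0,1,2$. These functions solve the same Airy equation, and $\Ai_0+\Ai_1+\Ai_2=0$. With $\Psi=\frac23Z^{3/2}$ and $|Z|\ge1$, the standard bounds \cite[Section 9.7]{DLMF} read
\begin{equation}\label{airybd}
|Z|^{1/4}|\Ai_j(Z)|+|Z|^{-1/4}|\Ai_j'(Z)|\le Ce^{\mp|\Im\Psi|}.
\end{equation}
The upper sign holds in the sector $2\pi j/3\le\arg Z\le2\pi(j+1)/3$, and the lower sign holds everywhere.

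\emph{Step 2: the local variable.} Define $\rho>0$ by $2t\rho^3=c$, so that $x_n+4\xi t=6tp_n\rho$. Put
\[
Z=(3t)^{2/3}z^{-2/3}(z^2+2p_n\rho z+\rho^2),\qquad
\Omega=\big[(3t)^{2/3}z^{-2/3}(z-\bar z_0)^2\big]^{1/4},
\]
where $0\le\arg z\le\pi$, and $z_0$ is the root of the quadratic in $\C^+$. Note that $|z_0|=\rho$. We use three properties of these functions.
\begin{itemize}
\item[(1)] For real $z\neq0$, $\Psi$ is real and $|\Omega|^4=|Z|\ge c't^{2/9}$.
\item[(2)] For fixed $n$ and small $z$, we have $-2\pi/3\le\arg Z\le0$, $|\Omega|^4\asymp|Z|$, and $|\Im\Psi|=c\,|\Im(1/z)|+O(1)$.
\item[(3)] For $|z|\ge2\rho$, we have $0\le\arg Z\le4\pi/3$, $|\Omega|^4\asymp|Z|\ge1$, and
\begin{equation}\label{expand}
\Psi=2tz^2\Big(1+\frac{2p_n\rho}z+\frac{\rho^2}{z^2}\Big)^{3/2}
=\theta+\text{(real constant)}+\frac{c\,(3p_n-p_n^3)}{2z}+O\Big(\frac\rho{|z|^2}\Big).
\end{equation}
\end{itemize}
The range of $\arg Z$ in (3) follows by writing $Z$ as a positive multiple of $z^{1/3}(z/\rho+\rho/z+2p_n)$. In the region (3), the bound \eqref{airybd} becomes
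\begin{equation}\label{airy3}
|\Omega\Ai_0|+|\Omega^{-1}\Ai_0'|\le C|e^{i\Psi}|,\qquad
|\Omega\Ai_1|+|\Omega^{-1}\Ai_1'|\le C|e^{-i\Psi}| .
\end{equation}

\emph{Step 3: the maximum principle.} Both triples sum to zero, so
\[
W:=\frac\Omega S\,(Y_0\Ai_1-Y_1\Ai_0)=\frac\Omega S\,(Y_1\Ai_2-Y_2\Ai_1).
\]
This function is analytic in $D$. For each $n$ it is bounded near $z=0$, by the second expression, (2) and \eqref{airybd}. By the first expression, it is bounded by $C$ at all other points of $\partial D$: use (1) on the diameter, and \eqref{expand} and \eqref{airy3} on the semicircle. Hence $|W|\le C$ in $D$. The same argument bounds
\[
\widetilde W=\frac1{\Omega S}\,(Y_0\Ai_1'-Y_1\Ai_0').
\]

The Wronskian of $\Ai_0$ and $\Ai_1$ is a nonzero constant. Solving for $Y_0$ and $Y_1$ and using \eqref{airy3}, we obtain
\[
|Y_0|\le C|Se^{i\Psi}|,\qquad|Y_1|\le C|Se^{-i\Psi}|\qquad(2\rho\le|z|<\delta).
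\]
Let $n\to\infty$, so that $\rho\to0$. Since $(3p-p^3)/2=2\Phi(p)-1$, \eqref{lim} and \eqref{expand} give
\[
|\det(k_-,e)\,\alpha_+m_+(0;\phi)|\le C|S|^{2-2\Phi(p)},\qquad
|\det(e,k_+)\,\alpha_-m_-(0;\phi)|\le C|S|^{2\Phi(p)}
\]
throughout $D$. By \eqref{tau} and Lemma \ref{lem:rep}(iii), these are the required inequalities.

\emph{Step 4: the case $|p|\ge1$.} Let $p\ge1$. For $p'\in(0,1)$, let $x_n'\le x_n$ be the points that correspond to $p'$. By \eqref{energy}, $|m_-(x_n,t_n)|\le C|m_-(x_n',t_n)|$ in $D$. Hence $\tau(\alpha_-)\ge\Phi(p')\tau(a)$, and we let $p'\to1$. The case $p\le-1$ is symmetric.
\end{proof}

This proves Theorem \ref{thm:prof}(i). In particular, $a_\phi$ is analytic and nonzero near $0$ and $\infty$. So $\log|m_+(y;\phi)|\le C|\lam|/|\eta|$ near these points, on both sides of the real axis, and they are removable singularities by Lemma \ref{lem:ft}(i). If $\xi>0$ and $a_\phi$ is a finite product, then $m_+$ and $m_+^*=m_-/a_\phi$ are bounded near $\xi$ by \eqref{energy}, so $\xi$ is removable too. If $\xi\le0$, then $a_\phi$ is always a finite product. It remains to study the point $\xi$ when it is negative.

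\subsection{A negative stationary point}

\begin{lemma}\label{lem:neg}
Let $-\infty<\xi<0$, and let $r\ge0$ be the number of zeros of $a_{u_0^l}$ that converge to $\xi$. Then $m_+(y;\phi)$ has at most a pole of order $r$ at $\xi$.
\end{lemma}

\begin{proof}
For the solution $u^{l_n}$ at the point $(x_n+y,t_n)$, let
\[
g_n=\frac{m_{-,1}m_{+,2}}{\det(m_-,m_+)}=\Big(1-\frac{m_{-,2}}{m_{-,1}}\,\frac{m_{+,1}}{m_{+,2}}\Big)^{-1}.
\]
By \eqref{unit}, $\Re g_n>0$ on the negative axis. Let $\Pi_n=\prod(\lam-z)(\lam-\bar z)$, where $z$ runs over the $r$ zeros in question. The zeros are conserved, so $\Pi_ng_n$ is analytic in a fixed small rectangle above $\xi$. It is tempered by Lemma \ref{lem:ft}(ii), and has nonnegative real part on the axis. By Lemma \ref{lem:ft}(iv), $|\Pi_ng_n|\le C/\eta$ near $\xi$.

The factors $\alpha_\pm$ cancel in the limit, so
\[
\Pi_ng_n\to G:=(\lam-\xi)^{2r}\,m_{+,2}(y;\phi)\,m_{+,2}(y;\phi)^* .
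\]
The function $G=G^*$ is analytic in a punctured disc about $\xi$, and $|G|\le C/|\eta|$. By Lemma \ref{lem:ft}(i), applied to $\log^+|\varrho G|$ near circles of radius $\varrho$, it has at most a simple pole. It is nonnegative on the real axis, so it has no pole.

Since $\det(m_+^*,m_+)=1$, the identity \eqref{unit} holds for $\phi$. Therefore $(\lam-\xi)^rm_+(y;\phi)$ is bounded on the real axis near $\xi$. By Lemma \ref{lem:rep}(ii) and Lemma \ref{lem:ft}(i), it has exponential type zero in the variable $1/(\lam-\xi)$. The Phragm\'en--Lindel\"of theorem shows that it is bounded near $\xi$.
\end{proof}

The order of the pole does not depend on $y$, because the transfer matrices of \eqref{KN} are entire and invertible. This proves Theorem \ref{thm:prof}(ii).

\subsection{The mass of a profile}\label{sec:mass}

\begin{proof}[Proof of Theorem \ref{thm:prof}(iii)]
Insert the convergent expansions of $m_\pm(y;\phi)$ at $\zeta=\infty$ in \eqref{KN}. The leading terms give the formula for $\phi$, and they show that $h_y=m_{-,1}(y;\phi)$ satisfies
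\[
h_y(\infty)=\exp\Big(-\frac i2\int_{-\infty}^y|\phi|^2\Big).
\]
Also $h_y(0)=1$. Write $d=d(\phi)$. By \eqref{unit}, $h_y$ has no zeros on the negative axis, and its pole at $\xi$ has order exactly $d$.

Let $w(y)$ be $\wind(h_y)$ along the negative axis, with an arbitrarily small detour above $\xi$ if $d>0$. Then $w(y)-\int_{-\infty}^y|\phi|^2$ is continuous and lies in $4\pi\Z$, so it is constant. We compute $w(\pm\infty)$.

By Lemma \ref{lem:ft}(i) and Vitali's theorem, $h_y\to1$ as $y\to-\infty$ and $h_y\to a_\phi$ as $y\to+\infty$. The convergence is locally uniform near $[-\infty,0]$, except at the pole. If $d=0$, this gives $w(-\infty)=0$ and $w(+\infty)=4\sum\arg\lam_j$.

If $d>0$, fix a small disc $D$ about $\xi$. For large $|y|$, the argument principle shows that $h_y$ has $d$ zeros in $D$. Each zero in the upper half of $D$ adds $4\pi$ to $w(y)$, compared with the path that passes above $D$. As $y\to-\infty$ there are no zeros in the upper half, by \eqref{trunc} and Lemma \ref{lem:rep}(i). As $y\to+\infty$ there are none in the lower half, for the same reason, because $h_y=a_\phi m_{+,2}^*$. So $w(-\infty)=0$ and $w(+\infty)=4\sum\arg\lam_j+4\pi d$.
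\end{proof}

\section{Large-Time Asymptotics for Solutions of DNLS}\label{sec:large}

We first count the algebraic solitons and prove Theorem \ref{thm:mass}. Then we identify the bright profiles and prove Theorem \ref{thm:main}.

\subsection{Algebraic solitons and the distribution of mass}

Let $t_n\to\infty$. The masses of profiles whose centers move apart add up to at most $M$. So, after passing to a subsequence, there are finitely many profiles $\phi_i$ with mass at least $2\pi$ and centers $x_n^i$, such that:
\begin{itemize}
\item $|x_n^i-x_n^j|\to\infty$ for $i\ne j$;
\item along any further subsequence, every profile whose centers move away from all the $x_n^i$ has mass less than $2\pi$.
\end{itemize}
We call these the \emph{large profiles} of the sequence. By Theorem \ref{thm:prof}(iii), they include, up to translation, all nonzero profiles with negative finite parameter.

Fix a ray $\Gamma$ in the second quadrant whose argument exceeds that of every eigenvalue of $u_0$. Call $(x,t)$ \emph{good} if $m_{-,1}(x,t)$ has no zero on $\Gamma$. At good points define
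\begin{equation}\label{N}
N(x,t)=\frac1{4\pi}\big(M_-(x,t)-\wind_\Gamma(m_{-,1}(x,t))\big).
\end{equation}
By Proposition \ref{prop:tight}, $m_{-,1}$ has limits at both ends of $\Gamma$, uniformly in $(x,t)$. Hence the good set is open, $N$ is an integer, $N$ is locally constant, and the convergence of $m_{-,1}$ in \eqref{lim} is uniform on $\Gamma$. For fixed $t$, \eqref{lip} and \eqref{wind} give
\begin{equation}\label{Nends}
N(-\infty,t)=0,\qquad 4\pi N(+\infty,t)=M-\fm(\Lambda,\mu).
\end{equation}

\begin{lemma}\label{lem:count}
There are integers $n_\nu\ge0$, $\nu\in E'$, such that for every sequence $t_n\to\infty$ the large profiles with parameter $\nu$ satisfy $\sum d(\phi_i)=n_\nu$. Moreover
\[
M=\fm(\Lambda,\mu)+4\pi\sum n_\nu .
\]
If $(x_n,t_n)$ has profile $0$ and parameter $\xi$, and $\xi$ is not a point $\nu$ with $n_\nu>0$, then
\begin{equation}\label{Mlim}
M_-(x_n,t_n)\to4\pi\sum_{\nu>\xi}n_\nu+\wind_\Gamma(\alpha_-).
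\end{equation}
\end{lemma}

\begin{proof}
Consider a sequence of points that are not good. The factor $\alpha_-$ has no zeros on $\Gamma$, so $m_{-,1}(0;\phi)$ has one. By \eqref{trunc} and Lemma \ref{lem:rep}(i), the profile has mass at least $2\pi$. Hence there is an $L$ such that, for large $n$, all points $(x,t_n)$ at distance at least $L$ from the $x_n^i$ are good.

Take $L$ large. By \eqref{lim}, $4\pi\big(N(x_n^i+L,t_n)-N(x_n^i-L,t_n)\big)$ converges to
\[
\int_{-L}^L|\phi_i|^2-\wind_\Gamma(m_{-,1}(L;\phi_i))+\wind_\Gamma(m_{-,1}(-L;\phi_i)).
\]
As $L\to\infty$ this multiple of $4\pi$ tends to $\|\phi_i\|_2^2-\wind_\Gamma(a_{\phi_i})$, which equals $4\pi d(\phi_i)$ by Theorem \ref{thm:prof}(iii). Together with \eqref{Nends}, this shows that away from the centers
\begin{equation}\label{Nsum}
N(x,t_n)=\sum_{x_n^i<x}d(\phi_i).
\end{equation}

Now suppose that $\xi\notin E'$ and that $\Lambda_\xi$ is empty. This excludes only countably many $\xi$. Every profile with parameter $\xi$ vanishes, by Theorem \ref{thm:prof}. So $(-4\xi t,t)$ is good for all large $t$, and $N$ is eventually constant on this line. Choose two such lines that separate $\nu$ from the other points of $E'$. By \eqref{Nsum}, the difference of the two constants is the sum of $d(\phi_i)$ over the profiles with parameter $\nu$. This sum is therefore the same for all sequences; call it $n_\nu$. The remaining claims follow from \eqref{N}, \eqref{Nends} and \eqref{Nsum}.
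\end{proof}

We define $E=\{\nu\in E':n_\nu>0\}$. Every profile with parameter outside $E$ has $d(\phi)=0$. Theorem \ref{thm:main}(iv) follows from Section \ref{sec:time} and the mass identity in Lemma \ref{lem:count}.

\begin{lemma}\label{lem:far}
Let $\phi$ be a profile with parameter $\xi\in\R\setminus E$, and suppose that $|x_n+4\xi t_n|\ge\sqrt{t_n}$. Then $\phi=0$. We have $B_-=B_\xi$ if $x_n+4\xi t_n>0$ for all $n$, and $B_+=B_\xi$ if $x_n+4\xi t_n<0$ for all $n$.
\end{lemma}

\begin{proof}
Put $X_n=x_n+4\xi t_n$, and suppose that $X_n>0$. At $\lam_j\in\Lambda_\xi$, the $k$th derivative of $e^{2i\theta}$ is $O\big((t_n+X_n)^ke^{-2X_n\Im\lam_j}\big)$, which tends to zero. By \eqref{cong} and \eqref{lim}, $\alpha_-m_-(0;\phi)\equiv0\pmod{B_\xi}$. So $B_-=B_\xi$ and $a_\phi=1$. Theorem \ref{thm:prof}(iii) now gives $\phi=0$. The case $X_n<0$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mass}]
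Lemma \ref{lem:count} gives $\sigma(\R)=M$. Take any sequence of times, and let $x_n$ be the points in (i) or (ii). The profile vanishes, in case (i) by Theorem \ref{thm:prof} and in case (ii) by Lemma \ref{lem:far}. The same results determine $\alpha_-$. Insert it in \eqref{Mlim} and use \eqref{wind}.
\end{proof}

\subsection{Identification of the profiles}

\begin{lemma}\label{lem:bright}
Let $\phi$ be a profile with parameter $\xi\in\R\setminus E$. Then $Q_\xi(x_n+y,t_n)\to\phi(y)$ for every $y$.
\end{lemma}

\begin{proof}
If $|x_n+4\xi t_n|\ge\sqrt{t_n}$, both sides vanish in the limit, by Lemma \ref{lem:far} and Lemma \ref{lem:sol}(iii). So we may assume that $|x_n+4\xi t_n|\le\sqrt{t_n}$, and then $p=0$.

Write $B=B_\xi$. Let $m^n$ be the admissible vector of Lemma \ref{lem:sol}(ii) that defines $Q_\xi$ at $(x_n+y,t_n)$. Put $\hat m_\pm^n=m_\pm(x_n+y,t_n)/\beta_\pm^0$. By \eqref{cong} and Definition \ref{def:Q}, the pairs $(\hat m^n_-,\hat m^n_+)$ and $(Bm^{n*},m^n)$ satisfy the same congruence modulo $B$. Hence
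\[
\hat m_-^n\otimes m^n\equiv\hat m_+^n\otimes Bm^{n*}\pmod B .
\]
By Theorem \ref{thm:prof}, $\hat m_+^n\to\hat m:=B_+m_+(y;\phi)$ and $\hat m_-^n\to B_-m_-(y;\phi)=B\hat m^*$. Since $d(\phi)=0$, the vector $\hat m$ is admissible. By Lemma \ref{lem:sol}(i), every limit point of $m^n$ equals $\hat m$. Now compare \eqref{Qdef} with Theorem \ref{thm:prof}(iii).
\end{proof}

\begin{lemma}\label{lem:A}
Let $\nu\in E$ and $J_t=\{x:|x+4\nu t|\le4\eps t\}$, with $\eps>0$ small. There is a function $A_\nu$ as in Theorem \ref{thm:main}(ii) such that $\|u(t)\one_{J_t}-A_\nu(t)\|_*\to0$.
\end{lemma}

\begin{proof}
Choose $\eps$ so that $[\nu-\eps,\nu+\eps]$ is negative, and contains no other point of $E'$ and no other real part of an eigenvalue. Let $t_n\to\infty$. Every nonzero profile centered in $J_{t_n}$ has parameter $\nu$ and is a translate of a large profile. So, along a subsequence,
\[
\Big\|u(t_n)\one_{J_{t_n}}-\sum_i\phi_i(\cdot-x_n^i)\Big\|_*\to0,
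\]
where the sum runs over the large profiles with parameter $\nu$. They are multi-solitons by Theorem \ref{thm:prof}(ii). By Lemma \ref{lem:count}, they have the eigenvalue $\nu$ with total multiplicity $n_\nu$.

Let $\lam_j\in\Lambda_\nu$, and count the zeros of $m_{-,1}(x,t_n)$ inside a small circle about $\lam_j$. By Theorem \ref{thm:prof}(i), for large $n$ the count is $0$ at the left end of $J_{t_n}$, and is the multiplicity of $\lam_j$ in $\Lambda$ at the right end. At distance at least $L$ from the $x_n^i$, with $L$ large, there are no zeros on the circle, so the count is locally constant. Across $x_n^i$ it increases by the multiplicity of $\lam_j$ in $a_{\phi_i}$. Hence the nonreal eigenvalues of the $\phi_i$ make up $\Lambda_\nu$ exactly.

For each $t$, consider the infimum of
\[
\Big\|u(t)\one_{J_t}-\sum\phi_i\Big\|_*+\sum_{i\ne j}\int|\phi_i\phi_j|
\]
over all families of multi-solitons with the prescribed eigenvalues. We have shown that it tends to zero along a subsequence of every sequence $t_n\to\infty$. So it tends to zero. Define $A_\nu(t)$ by a family that comes within $1/t$ of the infimum. The localization in Theorem \ref{thm:main}(ii) follows because all other profiles centered in $J_t$ vanish.
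\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Parts (ii) and (iv) have been proved. Let $r$ be the function inside the norm in \eqref{main}. Choose $(x_n,t_n)$ so that $\|r(t_n)\|_{L^2(x_n,x_n+1)}$ tends to $\limsup\|r(t)\|_*$. Pass to a profile $\phi$, with parameter $\xi$.

The terms $Q_{\xi'}$ and $A_{\xi'}$ with $\xi'\ne\xi$ tend to zero on $(x_n,x_n+1)$, by Lemmas \ref{lem:sol}(iii) and \ref{lem:A}. If $\xi\in\Xi$, then $r$ tends to zero there, by Lemma \ref{lem:bright} and the boundedness of $Q_\xi$. If $\xi\in E$, the same follows from Lemma \ref{lem:A}. In every other case $r(x_n+\cdot,t_n)\to\phi$ in $L^2(0,1)$. Then $\|\phi\|_2^2\le M_\xi$ by Theorem \ref{thm:prof}, where $M_{\pm\infty}=0$. This proves (i).

If $u_0\in H^s$ with $s>1/2$, then $u(t)$ is bounded in $H^s$. So translates of $u$ converge locally uniformly to their profiles, and the profiles are bounded in $H^s$. The proofs of Lemma \ref{lem:A} and of (i) then work with the $L^\infty$ norm. In the last step we use $\|\phi\|_\infty\le C\|\phi\|_2^{1-1/(2s)}$. This proves (iii).
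\end{proof}

\appendix

\section{Solutions for Reflectionless Scattering Data}\label{app:sol}

This appendix is a version of the standard dressing method; see \cite{JLPS1} for simple eigenvalues and \cite{GLL} for multiple ones. Let $B=\fa[\Lambda_\xi,0]$, where the points $\lam_j=\zeta_j^2$ lie on the line $\Re\lam=\xi$ and $\sum\arg\lam_j<\infty$. Call a vector $m(\zeta)$ \emph{admissible} if:
\begin{itemize}
\item it is meromorphic on the sphere, except possibly at $\pm\sqrt\xi$ when $\xi>0$;
\item $m_1$ is odd, $m_2$ is even, $m(0)=e_2$, and $\det(m^*,m)=1$;
\item $m$ and $Bm^*$ are bounded in the first quadrant.
\end{itemize}
Both $e_2$ and $Be_2$ are admissible. An admissible vector is regular at infinity, with $|m_2(\infty)|=1$.

\begin{lemma}\label{lem:sol}
Let $\gamma$ be any nonvanishing jets at the zeros of $B$.
\begin{itemize}
\item[(i)] If $m$ and $\tilde m$ are admissible and $Bm^*\otimes\tilde m\equiv m\otimes B\tilde m^*\pmod B$, then $m=\tilde m$.
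\item[(ii)] For each $(x,t)$ there is exactly one admissible $m$ with
\begin{equation}\label{interp}
Bm^*\equiv\gamma e^{2i\theta}m\pmod B .
\end{equation}
These vectors form a normal family away from the poles and from $\pm\sqrt\xi$ when $\xi>0$, and all their limits are admissible.
\item[(iii)] The function
\begin{equation}\label{Qdef}
Q(x,t)=\lim_{\zeta\to\infty}2i\zeta\,m_1/m_2
\end{equation}
is a bounded solution of \eqref{DNLS}, and $\sup_{|x+4\xi t|\ge\sqrt t}|Q(x,t)|\to0$ as $t\to\infty$.
\end{itemize}
\end{lemma}

We call $Q$ the reflectionless solution with eigenvalues $\Lambda_\xi$ and norming data $\gamma$.

\begin{proof}
(i) Let $R=(m^*,m)(\tilde m^*,\tilde m)^{-1}$. In the first quadrant, $BR$ is bounded, and by hypothesis it vanishes at the zeros of $B$. Division by a Blaschke product preserves boundedness, so $R$ is bounded there. By parity and by the symmetry $*$, it is bounded in all four quadrants. Liouville's theorem gives $R=R(0)=I$.

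(ii) Uniqueness follows from (i). Suppose first that $B$ has degree $K<\infty$. Seek
\[
m=e_2+\frac{\big(\zeta q_1(\lam),\,\lam q_2(\lam)\big)}{\prod_j(\lam-\bar\lam_j)},\qquad\deg q_1,\ \deg q_2<K .
\]
Then \eqref{interp} is a square real-linear system for the coefficients of $q_1$ and $q_2$. Consider a solution of this system, or of the homogeneous system obtained by dropping $e_2$. By \eqref{interp}, the rational function $\det(m^*,m)$ has no poles in $\C^+$. By symmetry it has none at all, so it equals its value at $0$. For real $\zeta$ it equals $|m|^2$. So the homogeneous system has only the zero solution, and the inhomogeneous system has a solution with $\det(m^*,m)=1$.

In the upper half of the $\zeta$-plane, $m$ has poles only at the points $-\bar\zeta_j$, and $|m|=1$ on the boundary. The maximum principle and parity give, in the first quadrant,
\begin{equation}\label{solbd}
|m|,\ |Bm^*|\le\prod_j\Big|\frac{\zeta+\zeta_j}{\zeta+\bar\zeta_j}\Big|\le\exp\Big(2\sum_j\tan\arg\zeta_j\Big).
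\end{equation}
If $B$ is infinite, then $\xi>0$ and this bound is uniform over the finite subproducts. A limit of the corresponding vectors solves \eqref{interp} and satisfies the same bound. Normality follows from \eqref{solbd}.

(iii) Boundedness follows from normality near $\zeta=\infty$. For finite $B$, let $\psi=(m^*,m)e^{-i\theta\sigma_3}$, where $\sigma_3=\operatorname{diag}(1,-1)$. By \eqref{interp}, $\psi_x\psi^{-1}$ and $\psi_t\psi^{-1}$ have no finite poles. They are thus polynomials in $\zeta$ that vanish at $0$. Expansion at infinity identifies them with the Kaup--Newell Lax pair for $Q$, so $Q$ solves \eqref{DNLS}. The Lax equations on a large circle bound all derivatives of $Q$, so this passes to infinite $B$.

Finally, let $t_n\to\infty$ and $x_n+4\xi t_n\ge\sqrt{t_n}$. As in Lemma \ref{lem:far}, every limit of $m$ satisfies $Bm^*\equiv0\pmod B$. It equals $e_2$ by (i), so $Q(x_n,t_n)\to0$. On the other side, every limit satisfies $m\equiv0\pmod B$ and equals $Be_2$.
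\end{proof}

For finite $B$ and fixed $t$, the linear system above converges exponentially fast as $x\to\pm\infty$ to the invertible systems solved by $e_2$ and $Be_2$. So $Q(t)$ decays exponentially, $m$ is its Jost solution $m_+$, and $a_Q=B$. The argument of Section \ref{sec:mass} then gives $\|Q\|_2^2=4\sum\arg\lam_j$.

\begin{lemma}\label{lem:alg}
A multi-soliton $\phi$ whose only eigenvalue is $-\kappa<0$, with multiplicity one, is \eqref{alg} up to a translation and a constant phase.
\end{lemma}

\begin{proof}
Write $m_+=(\zeta r,\,1-\lam w)/(1+\lam/\kappa)$, with $r$ and $w$ functions of $x$. Then \eqref{KN} gives
\[
r'=\phi,\qquad\phi w=-2ir,\qquad w'=\bar\phi r .
\]
The identity $\det(m_+^*,m_+)=1$ gives $w=e^{i\varphi}/\kappa$ and $|r|^2=2(1+\cos\varphi)/\kappa$, with $\varphi$ real. Hence $\varphi'=4\kappa(1+\cos\varphi)$. Since $\phi\neq0$, we get $\tan(\varphi/2)=4\kappa x$ after a translation. Then $r'=-2ir/w$ shows that $r$ is $2\kappa^{-1/2}e^{2i\kappa x}/(1+4i\kappa x)$ times a constant phase. Its derivative is \eqref{alg} up to a phase.
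\end{proof}

\section{Soliton-Free Data Whose Solution Does Not Scatter}\label{app:ex}

\begin{proof}[Proof of Proposition \ref{prop:ex}]
Let $\zeta_n=1+i/n$, and put
\[
\varphi(\zeta)=\Big(\frac{1-\zeta/\zeta_n}{1-\zeta/\bar\zeta_n}\Big)^n,\qquad B=\varphi(\zeta)\varphi(-\zeta).
\]
Let $Q^n$ be the reflectionless solution with the $n$-fold eigenvalue $\zeta_n^2$ and $\gamma=-1$. At $x=t=0$, the vector
\[
m=\tfrac12\big(\varphi(\zeta)-\varphi(-\zeta),\ \varphi(\zeta)+\varphi(-\zeta)\big)
\]
is admissible and solves \eqref{interp}, because $\varphi^*=1/\varphi$. So \eqref{Qdef} gives $Q^n(0,0)=4$.

By \eqref{solbd}, the vectors $m$ are bounded on $|\zeta|=3$, uniformly in $n$ and $x$. By \eqref{KN}, so are their $x$-derivatives. Hence the functions $Q^n(\cdot,0)$ are uniformly bounded and uniformly Lipschitz. Their mass is $8n\arctan(1/n)\le8$. A subsequence therefore converges locally uniformly to some $u_0$ with $u_0(0)=4$ and $0<M\le8$.

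By \eqref{arc}, $B\to\fa[\emptyset,8\delta_1]$. Lemma \ref{lem:fact} shows that $u_0$ has no eigenvalues and that $\mu$ is a multiple of $\delta_1$. Since $M<4\pi$, the set $E$ is empty, and Theorem \ref{thm:mass} gives $\mu=M\delta_1$. The remaining claims follow from Theorems \ref{thm:main} and \ref{thm:mass}(ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKV} R. Badreddine, R. Killip, M. Vi\c san, \emph{Asymptotic stability of Benjamin--Ono multisolitons in $L^2(\R)$}, arXiv:2606.12951.

\bibitem{BLP} H. Bahouri, T. M. Leslie, G. Perelman, \emph{$H^s$ bounds for the derivative nonlinear Schr\"odinger equation}, arXiv:2107.12297.

\bibitem{BP} H. Bahouri, G. Perelman, \emph{Global well-posedness for the derivative nonlinear Schr\"odinger equation}, Invent. Math. 229 (2022); arXiv:2012.01923.

\bibitem{BLM} D. Bilman, L. Ling, P. D. Miller, \emph{Extreme superposition: rogue waves of infinite order and the Painlev\'e-III hierarchy}, Duke Math. J. 169 (2020).

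\bibitem{BM} D. Bilman, P. D. Miller, \emph{General rogue waves of infinite order: exact properties, asymptotic behavior, and effective numerical computation}, arXiv:2408.05390.

\bibitem{DZ} P. Deift, X. Zhou, \emph{A steepest descent method for oscillatory Riemann--Hilbert problems. Asymptotics for the MKdV equation}, Ann. of Math. 137 (1993).

\bibitem{Eck} J. Eckhardt, \emph{Long-time asymptotics for the Korteweg--de Vries equation with integrable reflectionless initial data}, arXiv:2311.01878.

\bibitem{Gar} J. B. Garnett, \emph{Bounded Analytic Functions}, Springer, 2007.

\bibitem{GGM} L. Gassot, P. G\'erard, P. D. Miller, \emph{A proof of the soliton resolution conjecture for the Benjamin--Ono equation}, arXiv:2601.10488.

\bibitem{GLL} B. Guo, L. Ling, Q. P. Liu, \emph{High-order solutions and generalized Darboux transformations of derivative nonlinear Schr\"odinger equations}, Stud. Appl. Math. 130 (2013).

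\bibitem{HKNV} B. Harrop-Griffiths, R. Killip, M. Ntekoume, M. Vi\c san, \emph{Global well-posedness for the derivative nonlinear Schr\"odinger equation in $L^2(\R)$}, arXiv:2204.12548.

\bibitem{HKV} B. Harrop-Griffiths, R. Killip, M. Vi\c san, \emph{Large-data equicontinuity for the derivative NLS}, Int. Math. Res. Not. (2023).

\bibitem{JLPS1} R. Jenkins, J. Liu, P. Perry, C. Sulem, \emph{Global well-posedness and soliton resolution for the derivative nonlinear Schr\"odinger equation}, arXiv:1706.06252.

\bibitem{JLPS2} R. Jenkins, J. Liu, P. Perry, C. Sulem, \emph{Soliton resolution for the derivative nonlinear Schr\"odinger equation}, Comm. Math. Phys. 363 (2018).

\bibitem{JLPS3} R. Jenkins, J. Liu, P. Perry, C. Sulem, \emph{Global existence for the derivative nonlinear Schr\"odinger equation with arbitrary spectral singularities}, Anal. PDE 13 (2020).

\bibitem{Kam} S. Kamvissis, \emph{Long time behavior for the focusing nonlinear Schr\"odinger equation with real spectral singularities}, Comm. Math. Phys. 180 (1996).

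\bibitem{KN} D. J. Kaup, A. C. Newell, \emph{An exact solution for a derivative nonlinear Schr\"odinger equation}, J. Math. Phys. 19 (1978).

\bibitem{KV} A. V. Kitaev, A. H. Vartanian, \emph{Asymptotics of solutions to the modified nonlinear Schr\"odinger equation: solitons on a nonvanishing continuous background}, SIAM J. Math. Anal. 30 (1999).

\bibitem{Kot} S. Kotani, \emph{On limit set of KdV flow: an extension of Remling theorem}, arXiv:1304.6785.

\bibitem{LPS} J. Liu, P. Perry, C. Sulem, \emph{Long-time behavior of solutions to the derivative nonlinear Schr\"odinger equation for soliton-free initial data}, Ann. Inst. H. Poincar\'e C 35 (2018).

\bibitem{DLMF} \emph{NIST Digital Library of Mathematical Functions}, dlmf.nist.gov.

\bibitem{Rem} C. Remling, \emph{The absolutely continuous spectrum of Jacobi matrices}, Ann. of Math. 174 (2011).

\bibitem{Zhou} X. Zhou, \emph{Direct and inverse scattering transforms with arbitrary spectral singularities}, Comm. Pure Appl. Math. 42 (1989).

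\end{thebibliography}

\end{document}
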